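\documentclass{amsart}
\usepackage{amssymb, amsfonts, amsmath, amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\MM{\mathbb{M}}
\def\theta{\vartheta}
\def\phi{\varphi}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\<{\langle}
\def\>{\rangle}
\def\dist{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newenvironment{rmk}{\begin{remark}\rm}{\end{remark}}

\begin{document}

\title[Convexity in higher codimension]{Lower curvature bounds and convexity in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed Riemannian manifold is shown to have sectional curvature $\ge\kappa$ if and only if it is isometric to a submanifold of a model space of curvature $\kappa$ along which the convex hull has angle at most $\arccos\frac13$. The constant is optimal: with any larger angle, every closed Riemannian manifold occurs. As a consequence, every closed Riemannian manifold is a primitive extremal subset of an Alexandrov space of curvature $\ge1$.
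\end{abstract}

\maketitle

This paper gives an extrinsic characterization of lower bounds on sectional curvature. Call a submanifold \emph{$\theta$-convex} if its projection to each of its normal spaces subtends an angle at most $\theta$ at the origin (see Definition~\ref{def:convex}). A smooth convex hypersurface is $0$-convex. Put
$$\alpha=\arccos\tfrac13,$$
and let $\MM^q(\kappa)$ be the complete simply connected $q$-dimensional space of constant curvature $\kappa$. Manifolds and submanifolds are $C^\infty$; closed manifolds are connected and have positive dimension.

\begin{thm}\label{thm:main}
For a closed Riemannian manifold $N$ and $\kappa\in\RR$, the following are equivalent:
\begin{enumerate}[(i)]
\item $N$ has sectional curvature $\ge\kappa$;
\item $N$ is isometric to an $\alpha$-convex submanifold of $\MM^q(\kappa)$ for some $q$;
\item $N$ is isometric to an $\alpha$-convex submanifold of a complete Riemannian manifold with sectional curvature $\ge\kappa$.
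\end{enumerate}
\end{thm}

In codimension one, the passage from convexity to curvature is well understood, even without smoothness. Alexander, Kapovitch and Petrunin \cite{AKP}, sharpening a theorem of Buyalo, showed that a convex hypersurface inherits the lower curvature bound of the ambient Riemannian manifold. Lebedeva \cite{lebedeva} has recently extended this to the boundary of any finite-dimensional Alexandrov space.

For surfaces, a converse is provided by the solution of the Weyl problem: every positively curved metric on the $2$-sphere is that of a convex surface in $\RR^3$ \cite{nirenberg}. This fails in higher dimensions, since convex hypersurfaces in Euclidean space have nonnegative curvature operator. Nested sequences of convex hypersurfaces also satisfy a condition stronger than nonnegative sectional curvature \cite{petrunin:polyhedral}. Theorem~\ref{thm:main} supplies a notion of convexity for which the converse holds in every dimension, including the case of a non-strict curvature bound.

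Beyond $\alpha$, convexity puts no restriction at all on the metric:

\begin{thm}\label{thm:all}
Let $\theta>\alpha$ and $\kappa\in\RR$. Every closed Riemannian manifold is isometric to a $\theta$-convex submanifold of $\MM^q(\kappa)$ for some $q$. The submanifold can be chosen to lie in an arbitrarily small distance sphere.
\end{thm}

Since $\alpha<\pi/2$, this has a consequence in Alexandrov geometry, where the analogues of the boundary in higher codimension are the extremal subsets of Perelman and Petrunin \cite{PP}. A closed subset $E$ of an Alexandrov space is \emph{extremal} if, for $x\notin E$, any local minimum point $p$ of $\dist_x|_E$ satisfies $d_p\dist_x\le0$. It is \emph{primitive} if it is not a union of two smaller extremal subsets. It was asked in \cite[\S6.1]{PP} whether the intrinsic metric of a primitive extremal subset has curvature bounded below, and Petrunin found a counterexample \cite{petrunin:extremal}. It turns out that every Riemannian metric occurs, on every closed manifold.

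\begin{thm}\label{thm:extremal}
For any closed Riemannian manifold $N$ there is a closed convex hypersurface $X$ in a Euclidean space and a subset $F\subset X$ such that
\begin{enumerate}[(i)]
\item $X$ is an Alexandrov space of curvature $\ge1$, and $X\setminus F$ is smooth;
\item $F$ is the only nonempty proper extremal subset of $X$; in particular it is primitive;
\item $F$, with its intrinsic metric, is isometric to $N$.
\end{enumerate}
\end{thm}

The dimension of $X$ has to depend on $N$, since Fujioka \cite{fujioka} bounded the Betti numbers and the volume of extremal subsets in terms of dimension, diameter and lower curvature bound.

The embeddings are constructed in two stages. First $N$ is embedded with constant normal curvature. The result is then composed with a finite-dimensional approximation to Schoenberg's Gaussian embedding of Euclidean space in a Hilbert sphere \cite{schoenberg}, taken at a very small scale.

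\begin{defn}\label{def:convex}
Let $F$ be a submanifold of a complete Riemannian manifold $M$, and let $0\le\theta\le\pi$. For $p\in F$ and $v\in T_pM$, write $v^\perp$ for the component of $v$ orthogonal to $T_pF$. Then $F$ is called \emph{$\theta$-convex} if
$$\<v^\perp,w^\perp\>\ge\cos\theta\cdot|v^\perp|\cdot|w^\perp|$$
whenever $p\in F$ and $v,w$ are initial velocities of minimizing geodesics of $M$ from $p$ to points of $F$.
\end{defn}

If $M$ is Euclidean and $\theta\le\pi/2$, the inequality passes to sums with positive coefficients. So it says that the tangent cone at $p$ of the convex hull of $F$ is the product of $T_pF$ and a cone of angular diameter at most $\theta$.

\begin{lem}\label{lem:gauss}
Let $B$ be a symmetric bilinear map from a plane to a Euclidean space such that
$$\<B(v,v),B(w,w)\>\ge\tfrac13\,|B(v,v)|\cdot|B(w,w)|$$
for all $v,w$. Then $G(v,w)=\<B(v,v),B(w,w)\>-|B(v,w)|^2$ is nonnegative.
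\end{lem}

\begin{proof}
A change of basis multiplies $G$ by the square of the determinant, so it is enough to consider one basis. If $B(v,v)=0$ for some $v\ne0$, complete $v$ to a basis $v,w$. The hypothesis for the vectors $v\pm sw$, with $s\to0$, gives $B(v,w)=0$. Thus $G=0$.

Otherwise $|B(v,v)+B(w,w)|\ge c\cdot\max\{|v|^2,|w|^2\}$ for some $c>0$. Hence among bases of unit determinant there is one that minimizes $|H|$, where
$$H=\tfrac12\bigl(B(v,v)+B(w,w)\bigr).$$
Put $D=\frac12(B(v,v)-B(w,w))$. Comparison with the bases $e^sv$, $e^{-s}w$ gives $\<H,D\>=0$. The hypothesis now reads $|H|^2-|D|^2\ge\frac13(|H|^2+|D|^2)$; that is, $|D|^2\le\frac12|H|^2$.

The basis $(v+w)/\sqrt2$, $(w-v)/\sqrt2$ has the same $H$, with $B(v,w)$ in place of $D$. So $|B(v,w)|^2\le\frac12|H|^2$ as well, and
$$G(v,w)=|H|^2-|D|^2-|B(v,w)|^2\ge0.\qedhere$$
\end{proof}

The next lemma belongs to Gromov's theory of isometric immersions with prescribed curvature \cite[3.1.5]{gromov}, which is also used in \cite{petrunin:polyhedral}. We include a proof of the case needed here.

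\begin{lem}\label{lem:isotropic}
Let $N$ be a closed Riemannian manifold. For every sufficiently large $\lambda$ there is an isometric embedding $u\colon N\to\RR^n$ whose second fundamental form satisfies $|B(v,v)|^2=\lambda|v|^4$ for all $v\in TN$.
\end{lem}

\begin{proof}
Primes denote derivatives along geodesics of $N$. Thus, for a map $u\colon N\to\RR^n$, the derivative $u^{(j)}$ is a vector-valued homogeneous form of degree $j$ in the velocity $v$. Set
$$\mathcal D(u)=\bigl(|u'|^2,\,|u''|^2\bigr).$$
The operator $\mathcal D$ is additive under orthogonal direct sums of maps. We need an embedding with $\mathcal D(u)=(|v|^2,\lambda|v|^4)$.

Call $u$ \emph{free} if at each point any four forms of degrees $1,2,3,4$ can be written as $\<y,u'\>,\dots,\<y,u^{(4)}\>$ for some $y\in\RR^n$. The monomials of degree $\le4$ in the coordinates of any embedding give a free embedding. Scale it down and add a Nash embedding \cite{nash} of the remaining metric. This gives a free isometric embedding $u_0$.

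Let $u$ be free, and let $\sigma,\tau$ be fields of forms of degrees $2$ and $4$. At each point take the solution $y$ of least norm of
$$\<y,u'\>=0,\qquad\<y,u''\>=-\sigma,\qquad\<y,u'''\>=0,\qquad\<y,u^{(4)}\>=\tau+\sigma''.$$
Differentiating these identities gives $\<y',u'\>=\sigma$ and $\<y'',u''\>=\tau$. So on the open set of free maps, the linearization of $\mathcal D$ has a right inverse that is a differential operator in $u,\sigma,\tau$. By the Nash--Moser theorem \cite[III.1.1.3]{hamilton}, $\mathcal D$ maps every $C^\infty$-neighborhood of $u_0$ onto a set containing a $C^\infty$-neighborhood of $\mathcal D(u_0)$.

Fourth powers of linear forms span the space of quartic forms, and $|v|^4$ is a positive multiple of their average over the unit sphere. Therefore $|v|^4$ is an interior point of the convex cone they generate. For large $\lambda$ the same holds for $\lambda|v|^4-|u_0''|^2$, at every point of $N$. Locally this form is then a combination of fourth powers of differentials of functions, with smooth positive coefficients. Using cutoff functions whose squares add up to $1$, we get
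$$\lambda|v|^4-|u_0''|^2=\sum_j b_j^2\,(\phi_j')^4$$
with finitely many smooth functions $b_j,\phi_j$ on $N$.

Let $z_\omega$ be the map with complex coordinates $\omega^{-2}b_je^{i\omega\phi_j}$. The oscillating factors cancel in $\mathcal D(z_\omega)$, and
$$\mathcal D(z_\omega)\to\bigl(0,\ \lambda|v|^4-|u_0''|^2\bigr)\quad\text{in $C^\infty$ as }\omega\to\infty.$$
Hence for large $\omega$ there is an embedding $u_1$ close to $u_0$ with
$$\mathcal D(u_1)=(|v|^2,\lambda|v|^4)-\mathcal D(z_\omega).$$
Take $u=(u_1,z_\omega)$.
\end{proof}

Let $F$ be a submanifold of a Hilbert space that lies in the sphere of radius $t$ about the origin. For $p\in F$ and $y,z\in F\setminus\{p\}$, define
$$\gamma(y,z)=4t^2\cdot\frac{\<(y-p)^\perp,(z-p)^\perp\>}{|y-p|^2\cdot|z-p|^2},$$
where $\perp$ refers to $T_pF$. The radial component of $y-p$ has length $|y-p|^2/2t$, so $\gamma(y,y)\ge1$.

\begin{lem}\label{lem:sphere}
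Let $N$ be a closed Riemannian manifold with sectional curvature $\ge\kappa$. For every sufficiently small $t>0$, it is isometric to a submanifold $F$ of the sphere of radius $t$ in some $\RR^q$ such that
\begin{equation}\label{eq:goal}
6\gamma(y,z)-\gamma(y,y)-\gamma(z,z)\ge4\kappa t^2
\end{equation}
for all $p\in F$ and $y,z\in F\setminus\{p\}$.
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:isotropic} with some $\lambda\ge\kappa$ to regard $N$ as a submanifold of $\RR^n$. Below, $c$ and $C$ are positive constants that depend only on this submanifold and on $\kappa$.

\smallskip\noindent\emph{Step 1: the first embedding.}
For distinct $p,y\in N$ put
$$A_y=2(y-p)^\perp/|y-p|^2.$$
These vectors are uniformly bounded. We claim that
\begin{equation}\label{eq:A}
6\<A_y,A_z\>-|A_y|^2-|A_z|^2\ge4\kappa-C\bigl(|y-p|^2+|z-p|^2\bigr).
\end{equation}

Write $B_{vw}=B(v,w)$ and $R=\<R(v,w)w,v\>$. Polarizing $|B_{vv}|^2=\lambda|v|^4$ and applying the Gauss formula, we obtain
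\begin{align*}
3\<B_{vv},B_{ww}\>&=\lambda\bigl(|v|^2|w|^2+2\<v,w\>^2\bigr)+2R,\\
3|B_{vw}|^2&=\lambda\bigl(|v|^2|w|^2+2\<v,w\>^2\bigr)-R,\\
\<B_{vv},B_{vw}\>&=\lambda|v|^2\<v,w\>.
\end{align*}
The tensor $T=\nabla B$ is symmetric by the Codazzi equation. Differentiate the first two identities in the direction $v$ and the third in the direction $w$, keeping $v$ and $w$ parallel:
\begin{align*}
3\<T_{vvv},B_{ww}\>+3\<B_{vv},T_{vww}\>&=2\nabla_vR,\\
6\<T_{vvw},B_{vw}\>&=-\nabla_vR,\\
\<T_{vvw},B_{vw}\>+\<B_{vv},T_{vww}\>&=0.
\end{align*}
It follows that $\<T_{vvv},B_{ww}\>=\frac12\nabla_vR$. In particular, $\<T_{vvv},B_{vv}\>=0$.

Since the $A_y$ are bounded, it suffices to prove \eqref{eq:A} for $y=\exp_p(rv)$ and $z=\exp_p(sw)$, where $v,w$ are unit vectors and $r,s>0$ are small. We have $|y-p|^2=r^2+O(r^4)$ and
$$A_y=B_{vv}+\tfrac r3\,T_{vvv}+O(r^2),$$
and likewise for $z$. Put $\rho=R-\kappa|v\wedge w|^2\ge0$. By the identities above, the left side of \eqref{eq:A} equals
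$$4\kappa+4(\lambda-\kappa)\<v,w\>^2+4\rho+r\nabla_v\rho+s\nabla_w\rho+O(r^2+s^2).$$
Along a geodesic, with $v$ and $w$ parallel, $\rho$ is a nonnegative function on $\RR$ with bounded second derivative. Therefore $|\nabla_v\rho|,|\nabla_w\rho|\le C\sqrt\rho$, and
$$4\rho+r\nabla_v\rho+s\nabla_w\rho\ge-C(r^2+s^2).$$
This proves \eqref{eq:A}.

\smallskip\noindent\emph{Step 2: the Gaussian embedding.}
Let $\mu$ be a symmetric probability measure on $\RR^n$ with identity covariance matrix, either Gaussian or finitely supported. Put $k(x)=\int\cos\<\xi,x\>\,d\mu(\xi)$. The map
$$\Psi\colon\RR^n\to L^2(\mu;\CC),\qquad \Psi(y)(\xi)=t\,e^{i\<\xi,y\>/t},$$
is an isometric immersion into the sphere of radius $t$; the target is regarded as a real Hilbert space.

Consider $F=\Psi(N)$, and keep the names $p,y,z$ for the images of points of $N$. Set $x=(y-p)/t$ and $\bar x=(z-p)/t$, computed in $\RR^n$. Then
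$$\<\Psi(y),\Psi(z)\>=t^2k(x-\bar x),\qquad\<\Psi(y)-\Psi(p),d_p\Psi(v)\>=-t\<\nabla k(x),v\>.$$
Consequently, as long as $k(x),k(\bar x)<1$,
\begin{equation}\label{eq:gamma}
\gamma(y,z)=\frac{\Gamma_k(x,\bar x)+\<\nabla k(x)^\perp,\nabla k(\bar x)^\perp\>}{(1-k(x))(1-k(\bar x))},
\end{equation}
where $\perp$ refers to $T_pN\subset\RR^n$ and
$$\Gamma_k(x,\bar x)=1-k(x)-k(\bar x)+k(x-\bar x)-\<\nabla k(x),\nabla k(\bar x)\>.$$

Now let $\mu$ be Gaussian, so that $k(x)=e^{-|x|^2/2}$. Put
$$a=\tfrac12|x|^2,\qquad b=\tfrac12|\bar x|^2,\qquad Y=\frac a{e^a-1}\,A_y,\qquad Z=\frac b{e^b-1}\,A_z.$$
Then \eqref{eq:gamma} becomes
$$\gamma(y,z)=1+\frac{e^{\<x,\bar x\>}-1-\<x,\bar x\>}{(e^a-1)(e^b-1)}+t^2\<Y,Z\>.$$
The middle term is nonnegative. For $z=y$ it equals $2-j(a)$, where
$$j(a)=\frac{e^{2a}-4e^a+3+2a}{(e^a-1)^2}.$$
The numerator of $j$ vanishes at $0$ and has derivative $2(e^a-1)^2$, and $j(a)\to1$ as $a\to\infty$. Hence $j(a)\ge c\min\{1,a\}$. It follows that
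$$6\gamma(y,z)-\gamma(y,y)-\gamma(z,z)\ge c\min\{1,a+b\}+t^2\bigl(6\<Y,Z\>-|Y|^2-|Z|^2\bigr).$$

Assume $t\le1$. The vectors $Y,Z$ are bounded, $|Y-A_y|\le Ca$, and $|y-p|^2=2t^2a$; the same holds for $z$. By \eqref{eq:A}, the expression in parentheses is at least $4\kappa-C\min\{1,a+b\}$. So for all small $t$,
\begin{equation}\label{eq:margin}
6\gamma(y,z)-\gamma(y,y)-\gamma(z,z)\ge4\kappa t^2+\tfrac c2\min\{1,a+b\}.
\end{equation}

\smallskip\noindent\emph{Step 3: finite dimension.}
Fix such a $t$. Then $x$ and $\bar x$ range over a bounded set. The function
$$k_m(x)=\prod_{l=1}^n\left(\frac{2+\cos\bigl(x_l\sqrt{3/m}\,\bigr)}3\right)^{m}$$
corresponds to a finitely supported symmetric probability measure $\mu_m$. It has the same $5$-jet at the origin as the Gaussian $k$, so $\mu_m$ has identity covariance. Moreover, $k_m\to k$ with all derivatives on bounded sets as $m\to\infty$. Uniformly on the set in question, we therefore have
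$$1-k_m(x)=(1-k(x))\bigl(1+o(1)|x|^4\bigr),\qquad\nabla k_m(x)=\nabla k(x)+o(1)|x|^5.$$
In particular, for large $m$ the map $\Psi$ built from $\mu_m$ is injective on $N$.

The function $\Gamma_{k_m}-\Gamma_k$ vanishes together with its first derivatives along $x=0$ and along $\bar x=0$. Its $5$-jet at the origin is zero, and it tends to zero in $C^6$ on bounded sets. Taylor's formula, applied in $x$ and in $\bar x$, gives
$$\Gamma_{k_m}(x,\bar x)-\Gamma_k(x,\bar x)=o(1)\,|x|^2|\bar x|^2\bigl(|x|^2+|\bar x|^2\bigr).$$
Also $\nabla k(x)^\perp=-k(x)\,x^\perp=O(|x|^2)$, the denominator in \eqref{eq:gamma} is comparable to $|x|^2|\bar x|^2$, and $\gamma$ is bounded. Thus replacing $k$ by $k_m$ in \eqref{eq:gamma} changes $\gamma(y,z)$ by $o(1)(a+b)$, uniformly in $p,y,z$.

Since $a+b$ is bounded, the last term in \eqref{eq:margin} absorbs this error for large $m$. The space $L^2(\mu_m;\CC)$ is finite-dimensional, so the lemma follows.
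\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:all}]
Clearly (ii) implies (iii). Assume (iii), and let $B$ be the second fundamental form at $p$. Let $y$ be the point at time $r$ on the geodesic of $N$ with initial velocity $v$. The normal component of the ambient vector $\exp_p^{-1}y$ is $\frac12r^2B(v,v)+o(r^2)$. So $B$ satisfies the hypothesis of Lemma~\ref{lem:gauss} on each tangent plane, and the Gauss formula gives (i).

Now let $N$ be any closed Riemannian manifold, and let $\kappa_0\le\kappa$ be a lower bound for its sectional curvature. Take $F\subset\RR^q$ from Lemma~\ref{lem:sphere}, applied with $\kappa_0$ and a small $t$. Identify the sphere of radius $t$ isometrically with a small distance sphere in $\MM^q(\kappa)$.

For $\kappa\ne0$, this identification can be described as follows. The model space is a component of the quadric $\<p,p\>=1/\kappa$ in $\RR^q\times\RR$, with the Euclidean or Lorentzian product, and $F$ is translated along the last factor. The direction of the geodesic from $p$ to $y$ is that of the component of $y-p$ orthogonal to $p$, and $\<y-p,p\>=-\frac12|y-p|^2$. So the normal components in Definition~\ref{def:convex} are positive multiples of vectors with inner products
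$$\<(y-p)^\perp,(z-p)^\perp\>-\tfrac\kappa4\,|y-p|^2|z-p|^2.$$
This also holds for $\kappa=0$. After rescaling the vectors, the inner products become
$$\tilde\gamma(y,z)=\gamma(y,z)-\kappa t^2.$$
We have $\tilde\gamma(y,y)\ge1-\kappa t^2>0$, and \eqref{eq:goal} gives
$$6\tilde\gamma(y,z)\ge\tilde\gamma(y,y)+\tilde\gamma(z,z)-4(\kappa-\kappa_0)t^2.$$
By the inequality of arithmetic and geometric means,
$$\frac{\tilde\gamma(y,z)}{\sqrt{\tilde\gamma(y,y)\,\tilde\gamma(z,z)}}\ge\frac13-\frac{2(\kappa-\kappa_0)t^2}{3(1-\kappa t^2)}.$$
If (i) holds, we can take $\kappa_0=\kappa$, and this is (ii). In general the right side tends to $\frac13$ as $t\to0$, which proves Theorem~\ref{thm:all}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extremal}]
Fix $\theta\in(\alpha,\pi/2)$. By Theorem~\ref{thm:all}, we can identify $N$ with a $\theta$-convex submanifold $F\subset\RR^q$ lying in the sphere of radius $t$ about the origin. Here $t$ is as small as we please. Put $\delta=8t<1$, and regard $\RR^q$ as the first factor of $\RR^q\times\RR^2$.

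Let $Q$ be the set of centers of all closed balls of radius $\frac14$ in $\RR^{q+2}$ that contain $F$. Define
$$\phi(x)=\max_{c\in Q}|x-c|^2,\qquad K=\{\phi\le\tfrac1{16}\}.$$
Then $F\subset K$, the function $\phi-|x|^2$ is convex, and $\phi<\frac1{16}$ at the center of mass of $F$.

\smallskip\noindent\emph{Step 1: the tangent cones of $K$.}
Fix $p\in F$. Let $L_0\subset\RR^q$ be the closed convex cone generated by the vectors $(y-p)^\perp$, $y\in F$. Its angular diameter is at most $\theta$.

Let $n$ be a unit vector that has nonnegative inner product with all vectors of $T_pF\oplus L_0$, and let $\nu$ be the unit vector in the direction of $n-\delta p/t$. For $y\in F$ we have $\<-p/t,y-p\>=|y-p|^2/2t$, and so
$$\<\nu,y-p\>\ge\frac\delta{4t}\,|y-p|^2=2|y-p|^2.$$
This means that $p+\frac14\nu\in Q$. Hence $\phi(p)=\frac1{16}$, and every $v\in T_pK$ satisfies $\<\nu,v\>\ge0$. It follows that $\<n,v\>\ge-\delta|v|$.

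As $n$ is arbitrary, every $v\in T_pK$ lies within distance $\delta|v|$ of $T_pF\oplus L_0$. Since $T_pK$ is a convex cone containing $T_pF$, we get
$$T_pK=T_pF\oplus L,$$
where $L$ is a convex cone in the normal space and each unit vector of $L$ is within $\delta$ of $L_0$.

We claim that for small $t$, the boundary $\partial L$, with its intrinsic metric, is a cone over a space of diameter $<\pi/2$. Let $v=(v_1,v_2)$ and $w=(w_1,w_2)$ be unit vectors in $\partial L$, with $v_2,w_2\in\RR^2$. Then $|v_2|,|w_2|\le\delta$ and $|v-w|\le2\sin\frac\theta2+O(\delta)$. Points $(x_1,x_2)$ with $|x_1|\le1$ and $|x_2|=2\delta$ lie outside $L$.

By convexity, the plane $\{v_1\}\times\RR^2$ contains a ray from $v$ that misses the interior of $L$. The same holds for $w$. Follow these two rays until they meet the cylinder $|x_2|=2\delta$, and join the resulting points along the cylinder. This gives a path from $v$ to $w$ that avoids the interior of $L$ and has length at most $|v-w|+13\delta$. Its nearest-point projection to $L$ is no longer and lies in $\partial L$. For small $t$ its length is less than $\sqrt2$, uniformly in $p,v,w$, and the claim follows.

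\smallskip\noindent\emph{Step 2: smoothing away from $F$.}
We use the fine approximation theorem of Greene and Wu \cite{greene-wu}. It states that a locally strongly convex function on a Riemannian manifold can be approximated, within any positive continuous error function, by a smooth function with positive definite Hessian.

Apply it to $\phi-\frac12|x|^2$ on $\RR^{q+2}\setminus F$. For any $\eta>0$ we obtain a continuous function $h$ on $\RR^{q+2}$, smooth off $F$, such that $h-\frac12|x|^2$ is locally convex off $F$ and
$$|h-\phi|\le\eta\cdot\min\{1,\dist_F^2\}.$$
Almost every segment misses $F$, so $h-\frac12|x|^2$ is convex everywhere.

For small $\eta$, the set $K'=\{h\le\frac1{16}\}$ is a convex body. Its boundary $X$ contains $F$ and is smooth off $F$. Moreover $T_pK'=T_pK$ for $p\in F$, because $h$ and $\phi$ have the same differential at $p$. Lengths of curves in $F$ are their Euclidean lengths, so (iii) holds.

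The function $\phi$ is $\frac23$-Lipschitz on $\{\phi\le\frac19\}$. Since $h$ is convex and uniformly close to $\phi$, it is $1$-Lipschitz near $K'$ for small $\eta$. Mollifications of $h$ then have gradient of length $\le1$ near $X$ and Hessian $\ge1$. Their level sets at height $\frac1{16}$ have principal curvatures $\ge1$, and hence sectional curvature $\ge1$. As in \cite{AKP}, these level sets converge to $X$ in their intrinsic metrics \cite[Theorem 1.2]{petrunin:extremal}. This proves (i).

\smallskip\noindent\emph{Step 3: extremality.}
By the same convergence theorem, the tangent cone of $X$ at $p\in F$ is
$$T_pX=\partial(T_pK')=T_pF\times\partial L,$$
with the intrinsic metric. Suppose that $x\in X\setminus F$ and that $\dist_x|_F$ has a local minimum at $p$. Let $\xi$ be the direction at $p$ of a shortest path to $x$. The first variation inequality states that
$$d_p\dist_x(v)\le-\<\xi,v\>\quad\text{for all }v\in T_pX.$$
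Applied to $\pm v$ with $v\in T_pF$, it shows that $\xi$ lies in the factor $\partial L$. By Step~1, $\<\xi,v\>\ge0$ for every $v\in T_pX$. Thus $d_p\dist_x\le0$, and $F$ is extremal.

Finally, let $E$ be a nonempty proper extremal subset of $X$. We use two basic facts from \cite{PP}: $E$ contains no regular point of $X$, and $T_pE$ is extremal in $T_pX$ for $p\in E$. The first gives $E\subset F$. If $E\ne F$, then some small open ball of $F$ is disjoint from $E$ and touches it at a point $p$. Then $T_pE$ lies in a half-space of $T_pF$. But an extremal subset of $T_pF\times\partial L$ is invariant under the gradient flows of linear functions on $T_pF$, which are the translations. This contradiction proves (ii).
\end{proof}

\begin{rmk}
For $\kappa=0$, the number $\alpha$ is the only angle for which Theorem~\ref{thm:main} holds. Larger angles are excluded by Theorem~\ref{thm:all}. If a closed submanifold of Euclidean space is $\theta$-convex with $\theta<\alpha$, consider its farthest point from the origin. There $B(v,v)\ne0$ for all $v\ne0$, and the proof of Lemma~\ref{lem:gauss} gives strictly positive curvature. So a flat $2$-torus requires the angle $\alpha$.
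\end{rmk}

\begin{rmk}
The proofs give no useful estimate for $q$, and the implication (iii)$\Rightarrow$(i) is proved only for smooth submanifolds. In codimension two that implication holds with $\pi/2$ in place of $\alpha$, since $B$ then has two nonnegative components in a suitable orthonormal basis of the normal plane. Whether primitive extremal subsets of codimension two in a general Alexandrov space without boundary inherit the lower curvature bound is not decided here.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AKP} S. Alexander, V. Kapovitch and A. Petrunin, \emph{An optimal lower curvature bound for convex hypersurfaces in Riemannian manifolds}, Illinois J. Math. \textbf{52} (2008), 1031--1033; arXiv:1303.5884.

\bibitem{fujioka} T. Fujioka, \emph{Uniform boundedness on extremal subsets in Alexandrov spaces}, arXiv:1809.00603.

\bibitem{greene-wu} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 47--84.

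\bibitem{gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{hamilton} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. (N.S.) \textbf{7} (1982), 65--222.

\bibitem{lebedeva} N. Lebedeva, \emph{The boundary conjecture for Alexandrov spaces}, arXiv:2612.22842.

\bibitem{nash} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. (2) \textbf{63} (1956), 20--63.

\bibitem{nirenberg} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. \textbf{6} (1953), 337--394.

\bibitem{PP} G. Perelman and A. Petrunin, \emph{Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem}, St. Petersburg Math. J. \textbf{5} (1994), 215--227.

\bibitem{petrunin:extremal} A. Petrunin, \emph{Applications of quasigeodesics and gradient curves}, in: Comparison geometry, MSRI Publ. \textbf{30}, Cambridge Univ. Press, 1997, 203--219.

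\bibitem{petrunin:polyhedral} A. Petrunin, \emph{Polyhedral approximations of Riemannian manifolds}, Turkish J. Math. \textbf{27} (2003), 173--187.

\bibitem{schoenberg} I. J. Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. \textbf{44} (1938), 522--536.

\end{thebibliography}

\end{document}
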